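# Explicit good lattice points in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Good lattice points have been known to exist since 1959, but no explicit construction has been known in dimension $s\ge3$. For each fixed $s$ and every modulus $N$, we construct them deterministically in time polynomial in $\log N$. For $N=2^n$ we attain, also in polynomial time, the best known existence bounds, due to Bakhvalov and Bykovskii. We also give a closed formula whose convergence rate is optimal up to a factor $N^{o(1)}$.

## 1. Introduction

Fix $s\ge2$. The rank-1 lattice rule with modulus $N$ and generating vector $z\in\mathbb Z^s$ is
$$Qf=\frac1N\sum_{i=0}^{N-1}f(\{iz/N\}).$$
Its dual lattice is $L(z)=\{h\in\mathbb Z^s:h\cdot z\equiv0 \pmod N\}$. Put $r(h)=\prod_j\max(1,|h_j|)$ and
$$\rho(z)=\min_{h\in L(z)\setminus\{0\}}r(h),\qquad P_\alpha(z)=\sum_{h\in L(z)\setminus\{0\}}r(h)^{-\alpha}\quad(\alpha>1).$$
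Here $\rho\le N$ is the Zaremba index, and $P_\alpha\ge N^{-\alpha}$ is the worst-case error over functions with $|\hat f(h)|\le r(h)^{-\alpha}$. Let $D(z)$ be the discrepancy of the nodes with respect to axis-parallel boxes.

One speaks of *good lattice points*, or *optimal coefficients*, when $\rho\ge N/(\log N)^{O(1)}$. Implied constants depend only on $s$, and on $\alpha$ where it occurs.

### Previous results

*Existence.* Korobov [12] and Hlawka [9] introduced good lattice points by averaging arguments. For every $N$ there are vectors with
$$\rho\gg\frac N{(\log N)^s},\qquad P_\alpha\ll\frac{(\log N)^{\alpha s}}{N^\alpha},\qquad D\ll\frac{(\log N)^s}N; \tag{A}$$
see [17, Ch. 5]. For $s\ge3$ the best known existence bounds are
$$\rho\gg\frac N{(\log N)^{s-1}},\qquad P_\alpha\ll\frac{(\log N)^{\alpha(s-1)}}{N^\alpha},\qquad D\ll\frac{(\log N)^{s-1}\log\log N}N. \tag{B}$$
The first two go back to Bakhvalov [1], and the third is due to Bykovskii [3]. Random vectors are typically good (see, for example, [11]). The difficulty is to exhibit one deterministically.

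*Algorithms.* The fast component-by-component (CBC) construction of Nuyens and Cools [18] takes $O(N\log N)$ operations. Other methods include digit-by-digit search [13, 6], partial search [5], reduced search [4] and divisor theory [19]. For $s\ge3$, every deterministic method known to me with a proved near-optimal rate takes time exponential in the input length $\log N$.

*Formulas.* For $s=2$ there are explicit optimal rules for special moduli, such as the Fibonacci rules and the recent ones in [16]. For $s\ge3$ the best explicit rules known to me are those of Hua and Wang [10]. They give $D\ll_\varepsilon N^{-\theta+\varepsilon}$ and $P_\alpha\ll_\varepsilon N^{-\alpha\theta+\varepsilon}$ with $\theta=\frac12+\frac1{2(s-1)}$, whereas the optimal exponent is $\theta=1$. The absence of explicit constructions for $s\ge3$ is recorded, for example, in the abstract of [4].

### New results

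Call $z$ *admissible* if all its components are coprime to $N$.

**Theorem 1.** For each fixed $s$ there is a deterministic algorithm that, given any $N\ge2$, uses $(\log N)^{O(1)}$ bit operations and outputs an admissible $z$ satisfying (A) for all $\alpha>1$.

**Theorem 2.** For each fixed $s$ there is a deterministic algorithm that, given $N=2^n\ge4$, uses $n^{O(1)}$ bit operations and outputs an admissible $z$ satisfying (B) for all $\alpha>1$.

**Theorem 3.** Let $b\ge2$ and $n\ge1$ be integers, and put
$$N=b^n,\qquad m=\lfloor\sqrt n\rfloor,\qquad a=(b^m+1)^m,\qquad z=(1,a,\dots,a^{s-1}).$$
There is an effective constant $c=c(s,b)$ such that, with $\mathcal E=\exp(c\sqrt{\log N})$,
$$\rho(z)\ge N/\mathcal E,\qquad P_\alpha(z)\ll(\mathcal E/N)^\alpha,\qquad D(z)\ll\mathcal E/N.$$

Theorems 1 and 2 solve the construction problem when "explicit" means computable in deterministic polynomial time. Theorem 3 reaches the optimal exponent with no search at all, although its loss $\mathcal E$ exceeds every power of $\log N$. The results are asymptotic. The constants and the degrees of the running times grow with $s$, and I make no claim of practical speed.

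### The method

The algorithm of Theorem 1 resembles in form the reduced CBC construction of Dick, Kritzer, Leobacher and Pillichshammer [4]. They seek a vector $(Y_1z_1,\dots,Y_sz_s)$ with prescribed multipliers $Y_j=b^{w_j}$, so that $z_j$ ranges over a smaller set. Their error bound pays a factor $Y_j$, which decaying coordinate weights must absorb.

Theorem 1 also has a vector of this form and a CBC search over a reduced set. Our set consists of only $(\log N)^{O(1)}$ small primes, and there are no weights. We avoid the loss by constructing the multipliers $Y_j$ themselves, through an iteration of reduced searches. The main step is a contraction inequality (Lemma 4), in the spirit of those of Eskin, Margulis and Mozes [7].

Theorem 2 combines Korobov's digit-by-digit scheme [13] with conditional expectations and exact lattice point counting. Theorem 3 uses Hermite–Padé approximation and Mahler's determinant argument [14].

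Besides the prime number theorem and Mertens' estimate $\sum_{p\le x}(\log p)/p=\log x+O(1)$, we use three published results.

* **Barvinok [2].** In fixed dimension, the integer points of a rational polytope can be counted in deterministic polynomial time.
* **Selberg [15, Ch. 1].** For an interval $I\subseteq\mathbb R/\mathbb Z$ and an integer $K\ge1$, there are trigonometric polynomials $f^-\le1_I\le f^+$ of degree at most $K$ with $\int(f^+-f^-)=2/(K+1)$.
* **Hanson [8].** $\operatorname{lcm}(1,\dots,x)<3^x$.

## 2. Dual vectors in dyadic boxes

For $k\in\mathbb N_0^s$ write $|k|=\sum_jk_j$, and define
$$\Pi_k=\{h\in\mathbb Z^s:|h_j|<2^{k_j}\text{ for all }j\},\qquad Z_k(z)=\#(L(z)\cap\Pi_k),$$
$$S_t(z)=\sum_{|k|=t}(Z_k(z)-1).$$
The last sum has at most $(t+1)^{s-1}$ terms.

The number $Z_k(z)$ counts the integer points $(h,q)$ of the polytope in $\mathbb R^{s+1}$ given by $|h_j|\le2^{k_j}-1$ and $h\cdot z=qN$. We always store $z$ modulo $N$. By Barvinok's theorem, $Z_k(z)$ is therefore computable in time polynomial in $|k|+\log N$.

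Every nonzero $h\in\Pi_k$ has $r(h)<2^{|k|}$. Conversely, if $k_j$ is the bit length of $|h_j|$ (zero when $h_j=0$), then $h\in\Pi_k$ and $r(h)\ge2^{|k|-s}$. Also, every box with $|k|\le t$ lies in one with $|k|=t$. Hence
$$\rho\ge2^t\ \Longrightarrow\ S_t=0\ \Longrightarrow\ S_0=\dots=S_t=0\ \text{ and }\ \rho\ge2^{t-s}. \tag{1}$$

If $k'\le k$ componentwise, then $\Pi_k$ is covered by $2^{s+|k|-|k'|}$ translates of $\prod_j[0,2^{k_j'})$. Two points of $L(z)$ in the same translate differ by an element of $L(z)\cap\Pi_{k'}$. This gives the first inequality below, and the second then follows from (1):
$$Z_k\le2^{s+|k|-|k'|}Z_{k'},\qquad Z_k\ll1+2^{|k|}/\rho. \tag{2}$$

The discrepancy estimate in the next lemma plays the role of Bykovskii's bound by relative minima [3].

**Lemma 1.** For every $z$ and every integer $n\ge0$,
$$P_\alpha\ll\frac{(n+1)^{s-1}}{2^{\alpha n}}+\sum_{t\le n}2^{-\alpha t}S_t,\qquad D\ll\frac{(n+1)^{s-1}}{2^n}+\sum_{t\le n}2^{-t}S_t.$$

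*Proof.* Sorting vectors by bit lengths gives $P_\alpha\le2^{\alpha s}\sum_{t\ge0}2^{-\alpha t}S_t$. For each $k$ with $|k|=n+i$, choose $k'\le k$ with $|k'|=n$. Each $k'$ is chosen at most $(i+1)^{s-1}$ times, so (2) gives
$$S_{n+i}\le2^{s+i}(i+1)^{s-1}\big(S_n+(n+1)^{s-1}\big).$$
Since $\alpha>1$, summing over $i$ proves the first bound.

For the second, let $f(x)=\prod_jf_j(x_j)$ be the indicator of a box. For $t\ge1$ let $f^\pm_{j,t}$ be Selberg's polynomials for $f_j$ with $K=2^t-1$. Put $f^+_{j,0}=1$ and $f^-_{j,0}=0$. Set $\Delta_{j,0}=G_{j,0}=1$ and, for $t\ge1$,
$$\Delta_{j,t}=f^+_{j,t}-f^+_{j,t-1},\qquad G_{j,t}=(f^+_{j,t}-f^-_{j,t})+(f^+_{j,t-1}-f^-_{j,t-1}).$$
These polynomials have degree less than $2^t$, and
$$|\Delta_{j,t}|\le G_{j,t},\qquad|f_j-f^+_{j,t}|\le G_{j,t},\qquad\int G_{j,t}\le6\cdot2^{-t}.$$
A trigonometric polynomial $g$ with frequencies in $\Pi_k$ satisfies
$$\Big|Qg-\int g\Big|=\Big|\sum_{h\in L(z)\setminus\{0\}}\hat g(h)\Big|\le\|g\|_1(Z_k-1). \tag{3}$$

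Define
$$U_i=\sum_{k_1+\dots+k_i\le n}\ \prod_{j\le i}\Delta_{j,k_j}\prod_{j>i}f_j,$$
so that $U_0=f$. By (3), the integration error of $U_s$ is at most $6^s\sum_{t\le n}2^{-t}S_t$. Telescoping in $k_i$ gives
$$U_{i-1}-U_i=\sum_{k_1+\dots+k_i=n}\Big(\prod_{j<i}\Delta_{j,k_j}\Big)(f_i-f^+_{i,k_i})\prod_{j>i}f_j.$$
Each summand is bounded in absolute value by $G=\prod_jG_{j,k_j}$, where $k=(k_1,\dots,k_i,0,\dots,0)$. By (3), its integration error is at most $QG+\int G\le6^s2^{-n}(Z_k+1)$. Summing over $k$ and $i$ completes the proof. ∎

Let $1_u$ denote the indicator vector of $u\subseteq\{1,\dots,s\}$.

**Lemma 2.** Let $z$ be admissible, let $|u|=d\ge1$, and let $k$ vanish outside $u$. For every integer $l\ge0$,
$$Z_{k+l1_u}\ll2^{|k|+ld}/N+2^{l(d-1)}Z_k.$$

*Proof.* Since $z$ is admissible, $\Lambda=L(z)\cap\mathbb R^u$ has determinant $N$ in $\mathbb R^u$. Let $K$ be the open unit ball of the norm $\max_{j\in u}2^{-k_j}|x_j|$, and let $\lambda=2^l$. We must count $X=\Lambda\cap\lambda K$.

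Suppose that $X$ contains $d$ independent vectors. Their parallelepiped lies in $d\lambda K$ and contains a measurable fundamental domain $F$ of $\Lambda$. The sets $x+F$, for $x\in X$, are disjoint and lie in $(d+1)\lambda K$. Hence $N\,\#X\ll\lambda^d2^{|k|}$.

Otherwise $X$ lies in a subspace $V$ of dimension $d-1$. Take a maximal subset of $X$ with mutual distances at least $1$. Comparing volumes in $V$ shows that it has at most $(2\lambda+1)^{d-1}$ elements. Every point of $X$ differs from one of them by an element of $\Lambda\cap K$. Hence $\#X\le(2\lambda+1)^{d-1}Z_k$. ∎

**Lemma 3.** If $z$ is admissible, then $Z_k\ll2^{|k|}/N+(N/\rho)^s$ for every $k$.

*Proof.* Let $l=\lceil\log_2(N/\rho)\rceil$, $u=\{j:k_j\ge l\}$ and $d=|u|$. Let $k'$ agree with $k$ on $u$ and vanish elsewhere. Then $|k|-|k'|\le l(s-d)$, and $Z_k\ll2^{|k|-|k'|}Z_{k'}$ by (2). This settles the case $d=0$.

For $d\ge1$, apply Lemma 2 and (2) to $k'-l1_u$. Since $2^l\rho\ge N$,
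$$Z_{k'}\ll\frac{2^{|k'|}}N+2^{l(d-1)}\Big(1+\frac{2^{|k'|-ld}}\rho\Big)\ll\frac{2^{|k'|}}N+2^{l(d-1)}.$$
Multiplying by $2^{|k|-|k'|}$ proves the claim. ∎

## 3. Every modulus: proof of Theorem 1

We may assume that $N$ is large in terms of $s$, since for bounded $N$ the vector $(1,\dots,1)$ will do. Put
$$n=\lceil\log_2N\rceil,\qquad l=\lceil2s\log_2n\rceil,\qquad\tau=n-l.$$
Thus $2^l\asymp n^{2s}$. Write $\odot$ for the componentwise product. Both stages of the algorithm use the equivalence
$$h\in L(p\odot z)\iff p\odot h\in L(z).$$

### Stage I: the multipliers

Let $\mathcal P$ be the set of primes in $(2^{l-1},2^l)$ that do not divide $N$. Since $N$ has at most $n$ prime factors, $\#\mathcal P\gg2^l/l$.

**Lemma 4.** For every admissible $z$ there is $p\in\mathcal P^s$ with $S_\tau(p\odot z)\le\frac12S_\tau(z)$.

*Proof.* Choose $p_1,\dots,p_s$ independently and uniformly from $\mathcal P$. Fix $k$ with $|k|=\tau$ and a set $u$ of $d\ge1$ coordinates. Let $k'$ agree with $k$ on $u$ and vanish elsewhere.

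Suppose that $h\in L(p\odot z)\cap\Pi_k$ has support $u$. Then $g=p\odot h$ lies in $L(z)\cap\Pi_{k'+l1_u}$, has support $u$, and satisfies $p_j\mid g_j$ for all $j\in u$. The map $h\mapsto g$ is injective.

Now fix any $g\in\Pi_{k'+l1_u}$ with support $u$. For $j\in u$ we have $0<|g_j|<2^n$, so $g_j$ has at most $n/(l-1)$ divisors in $\mathcal P$. The probability that $p_j\mid g_j$ for all $j\in u$ is therefore $\ll(n2^{-l})^d$. By Lemma 2, the expected number of vectors $h$ as above is
$$\ll(n2^{-l})^dZ_{k'+l1_u}(z)\ll n^d\big(2^\tau/N+2^{-l}Z_k(z)\big)\ll n^{-s}Z_k(z).$$
The last step uses $2^\tau/N\le2^{1-l}$ and $Z_k\ge1$.

Summing over $u$ and $k$ gives
$$\mathbb E\,S_\tau(p\odot z)\ll n^{-s}\big(S_\tau(z)+n^{s-1}\big).$$
For large $N$, some $p$ therefore satisfies $S_\tau(p\odot z)\le\frac12S_\tau(z)+\frac14$. Both values of $S_\tau$ are integers, so the term $\frac14$ can be dropped. ∎

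Start from $z=(1,\dots,1)$, for which $S_\tau\le2^{O(n)}$. Repeatedly replace $z$ by the vector $p\odot z$, with $p\in\mathcal P^s$, that minimizes $S_\tau$. After $O(n)$ steps we reach an admissible vector $Y$ with $S_\tau(Y)=0$.

### Stage II: reduced CBC search

Put $T=n^{s+1}2^{sl}$, and define
$$W_j(z)=\sum_{|k|\le n}2^{-|k|}\,\#\{h\in L(z)\cap\Pi_k:h_j\ne0\}.$$
Each count is a difference of two values of $Z$, so $W_j$ is computable in polynomial time.

**Lemma 5.** Let $z$ be admissible with $S_\tau(z)=0$, and fix $j$. Let $z[p]$ be $z$ with its $j$th component multiplied by $p$. If $p$ minimizes $W_j(z[p])$ among the primes in $(T,T^2]$ not dividing $N$, then
$$W_j(z[p])\ll n^s/N\qquad\text{and}\qquad S_\tau(z[p])=0.$$

*Proof.* By (1), $N/\rho(z)\ll2^l$. With $\nu=n+sl$, Lemma 3 gives
$$Z_k(z)\ll2^{|k|}/N\qquad\text{whenever }|k|\ge\nu. \tag{4}$$

Call a prime *exceptional* if it divides $N$, or divides a nonzero coordinate of some $g\in L(z)\cap\Pi_k$ with $|k|=\nu$. By (4) there are $O(n^{s-1}2^{sl})$ such vectors $g$, and each contributes $O(n)$ primes. So there are $O(T/n)$ exceptional primes. Let $\mathcal R$ be the set of non-exceptional primes in $(T,T^2]$. By Mertens' estimate,
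$$\sum_{p\in\mathcal R}\frac{\log p}p\ge\log T-O(1)-O\Big(\frac{\log T}n\Big)\ge\frac12\log T. \tag{5}$$

Fix $p\in\mathcal R$, with $2^{i-1}\le p<2^i$. To each pair $(k,h)$ counted in $W_j(z[p])$, associate the pair $(k',g)$ obtained by replacing $k_j$ with $k_j+i$ and $h_j$ with $ph_j$. This map is injective, and
$$g\in L(z)\cap\Pi_{k'},\qquad g_j\ne0,\qquad p\mid g_j,\qquad2^{-|k|}\le2p\,2^{-|k'|}.$$
Since $p$ is not exceptional, $|k'|>\nu$. Also $|k'|\le\nu':=n+2\log_2T+1$. Therefore
$$\sum_{p\in\mathcal R}\frac{\log p}pW_j(z[p])\le2\sum_{\nu<|k'|\le\nu'}2^{-|k'|}\sum_{\substack{g\in L(z)\cap\Pi_{k'}\\g_j\ne0}}\ \sum_{p\mid g_j}\log p.$$
The innermost sum is at most $\log|g_j|\ll n$, and there are $O(n^{s-1}\log T)$ indices $k'$. By (4), the right side is $O(n^s(\log T)/N)$. Comparison with (5) proves the first claim.

For the second claim, a vector of $L(z[p])$ with $h_j=0$ lies in $L(z)$, so it contributes nothing to $S_\tau(z[p])$. Hence, for the minimizing $p$,
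$$S_\tau(z[p])\le2^\tau W_j(z[p])\ll n^{-s}.$$
The left side is an integer, so it vanishes for large $N$. ∎

Starting from $z^{(0)}=Y$, apply Lemma 5 for $j=1,\dots,s$ to obtain $z^{(1)},\dots,z^{(s)}$. Output
$$z=z^{(s)}=(Y_1p_1,\dots,Y_sp_s).$$
If the last nonzero coordinate of $h\in L(z)$ is the $j$th, then $h\in L(z^{(j)})$. Thus
$$W:=\sum_{t\le n}2^{-t}S_t(z)\le\sum_{j=1}^sW_j(z^{(j)})\ll n^s/N.$$
The $S_t$ are nonnegative integers. So $S_t=0$ whenever $t\le n$ and $2^tW<1$, and
$$\sum_{t\le n}2^{-\alpha t}S_t\le\sum_{t\le n}(2^{-t}S_t)^\alpha\le W^\alpha.$$
Now (1) and Lemma 1 give (A).

All primes used are at most $T^2=n^{O(1)}$ and can be listed by a sieve. The two stages test $n^{O(1)}$ candidates in total. Each test needs $O(n^s)$ values of $Z_k$ with $|k|\le n$. The running time is therefore polynomial in $n$. ∎

## 4. Powers of two: proof of Theorem 2

Let $N=2^n$ with $n$ large. Choose the components of $z$ independently and uniformly among the odd residues modulo $N$. For $h\ne0$, let $2^{v(h)}$ be the largest power of two dividing all components of $h$.

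Let $y$ have odd components, and let $1\le i\le n$. Conditionally on $z\equiv y\pmod{2^i}$, the residue $h\cdot z$ is uniform on the coset $h\cdot y+2^\kappa\mathbb Z$ modulo $2^n$, where $\kappa=\min(n,i+v(h))$. Hence
$$\Pr\big[h\in L(z)\mid z\equiv y\ (\mathrm{mod}\ 2^i)\big]=\begin{cases}2^{\kappa-n}&\text{if }2^\kappa\mid h\cdot y,\\0&\text{otherwise.}\end{cases} \tag{6}$$
The case $i=1$ gives $\Pr[h\in L(z)]\le2^{v(h)+1-n}$.

**The mean of $S_t$.** Let $|k|=t\le n$. A vector of $\Pi_k$ with exactly one nonzero coordinate never lies in $L(z)$. For each support of size at least two, at most $2^{s+t-2v}$ vectors of $\Pi_k$ have that support and are divisible by $2^v$. Summing over $v$, the supports and $k$ gives
$$\mathbb E[2^{-t}S_t]\le\mu:=4^{s+1}(n+1)^{s-1}/N.$$

**One criterion for all three bounds.** Let $\sigma$ be the largest integer with $2^\sigma\mu\le\frac14$, and put $w=n-\sigma+1$. Then $0\le\sigma<n$ and $w\ll\log n$. Define
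$$\Phi(z)=\sum_{t=\sigma}^n\Big(\frac1{(t-\sigma+1)^2}+\frac1w\Big)2^{-t}S_t(z).$$
Then $\mathbb E\Phi\le3\mu$.

Suppose that $\Phi(z)\le3\mu$. Then $S_\sigma\le3\mu2^\sigma<1$. By (1), $S_t=0$ for $t\le\sigma$, and $\rho\gg1/\mu$. Moreover,
$$\sum_{t\le n}2^{-t}S_t\le3w\mu,\qquad\sum_{t\le n}2^{-\alpha t}S_t\le3\mu\sum_{t\ge\sigma}(t-\sigma+1)^22^{-(\alpha-1)t}\ll\mu^\alpha.$$
By Lemma 1, $z$ satisfies (B).

**Finding such a vector.** Suppose that $z\bmod2^i$ has been fixed. Among its $2^s$ lifts modulo $2^{i+1}$, choose one that minimizes the conditional expectation of $\Phi$. This expectation never increases. After $n-1$ steps we obtain $z$ with $\Phi(z)\le3\mu$.

It remains to compute the conditional expectations. By (6), it suffices to count the vectors $h\in\Pi_k$ with $v(h)=v$ and $2^\kappa\mid h\cdot y$, for each $|k|\le n$ and $0\le v<n$. This count equals $C(v)-C(v+1)$, where, with $\kappa$ held fixed,
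$$C(v')=\#\{(g,q)\in\mathbb Z^{s+1}:\ 2^{v'}|g_j|\le2^{k_j}-1\text{ for all }j,\ \ 2^{v'}g\cdot y=2^\kappa q\}.$$
Barvinok's algorithm computes these numbers in time polynomial in $n$. ∎

## 5. A closed formula: proof of Theorem 3

In this section, coordinates are indexed by $0,\dots,s-1$.

**Proposition 6.** Let $B\ge2$ and $m\ge1$ be integers, and put $y=B+1$. Every nonzero $h\in\mathbb Z^s$ with $\sum_jh_jy^{jm}\equiv0\pmod{B^m}$ satisfies
$$r(h)\ge3^{-s^4m}\,y^{m+1-s}.$$

*Proof.* The solutions of the congruence form a lattice $L$ of determinant $B^m$. Put $H=3^{s^2m}$, and fix $d\in\mathbb N_0^s$ with $|d|=m$. We first construct $s$ independent vectors of $L$ whose $j$th coordinates are at most $2Hy^{d_j}$ in absolute value.

**Step 1: polynomials with small coefficients.** Fix $i$, and set $d_j'=d_j+\delta_{ij}$. The blocks
$$I_j=\{jm,\dots,jm+d_j'-1\}$$
are disjoint: either all have length at most $m$, or only one is nonempty. Their union $E\subseteq[0,sm]$ has $m+1$ elements. Let $M=\operatorname{lcm}(1,\dots,sm)$. For $e\in E$ define
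$$\pi_e=\prod_{e'\in E\setminus\{e\}}(e-e'),\qquad c_e=\frac{M^{s-1}\prod_jd_j'!}{\pi_e}.$$

Write $e=jm+t\in I_j$. Its own block contributes $t!\,(d_j'-1-t)!$ to $|\pi_e|$. Any other nonempty block $I_{j'}$ contributes a product of $d'_{j'}$ consecutive positive integers, which equals $d'_{j'}!\binom x{d'_{j'}}$ for some $x\le sm$. By Legendre's formula, every prime power dividing this binomial coefficient is at most $x$, so the coefficient divides $M$. Thus $c_e$ is a nonzero integer. By Hanson's bound,
$$|c_e|\le d_j'\binom{d_j'-1}tM^{s-1}\le4^m3^{s(s-1)m}\le H.$$

Let $F_i(X)=\sum_{e\in E}c_eX^e$. For a polynomial $q$, the sum $\sum_eq(e)/\pi_e$ is the coefficient of degree $m$ in its Lagrange interpolant on $E$. This sum vanishes when $\deg q<m$. Taking falling factorials for $q$ shows that $(X-1)^m$ divides $F_i$ in $\mathbb Z[X]$.

Grouping terms by blocks, write
$$F_i(X)=\sum_jA_{ij}(X)X^{jm}.$$
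Then $\deg A_{ii}=d_i$, and $\deg A_{ij}<d_j$ for $j\ne i$, with the convention $\deg0=-\infty$.

**Step 2: independence.** By these degree conditions, $\det(A_{ij}(X))$ has degree exactly $m$. Adding $X^{jm}$ times column $j$ to column $0$, for each $j\ge1$, turns column $0$ into $(F_i)_i$. So the determinant is divisible by $(X-1)^m$, and is therefore a nonzero constant multiple of $(X-1)^m$.

It follows that the vectors $v_i=(A_{ij}(y))_j$ are linearly independent. They lie in $L$ because $B^m\mid F_i(y)$. Their coordinates satisfy
$$|A_{ij}(y)|\le H(1+y+\dots+y^{d_j})\le2Hy^{d_j}.$$

**Step 3: excluding short vectors.** Let $h\in L\setminus\{0\}$. Replacing a suitable $v_i$ by $h$ preserves independence, and the resulting determinant is a nonzero multiple of $B^m$. Therefore
$$B^m\le s!\,(2H)^{s-1}y^m\max_j|h_j|y^{-d_j}.$$
Since $s!\,2^{s-1}(y/B)^m\le(s!\,2^s)^m\le H$, we conclude:
$$\text{for every }d\text{ with }|d|=m\text{ there is }j\text{ with }H^s|h_j|\ge y^{d_j}. \tag{7}$$

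Let $t_j$ be the least nonnegative integer with $y^{t_j}>H^s|h_j|$. If $\sum_jt_j\le m$, then any $d\ge(t_j)_j$ with $|d|=m$ contradicts (7). Hence $\sum_jt_j\ge m+1$. By minimality, $y^{t_j}\le yH^s\max(1,|h_j|)$. Multiplying over $j$ gives $y^{m+1}\le y^sH^{s^2}r(h)$, which is the claim. ∎

To prove Theorem 3, take $B=b^m$. Then $B^m$ divides $N$, so Proposition 6 applies to every nonzero $h\in L(z)$. Since $N\le B^mb^{2m}$,
$$\rho(z)\ge3^{-s^4m}B^m(2B)^{1-s}\ge N\big(3^{s^4}2^{s-1}b^{s+1}\big)^{-\sqrt n}.$$
Apply Lemma 1 with $\lfloor\log_2\rho\rfloor$ in place of $n$. By (1) its sums vanish, so
$$P_\alpha\ll(\log N)^{s-1}\rho^{-\alpha},\qquad D\ll(\log N)^{s-1}\rho^{-1}.$$
Enlarging $c$ absorbs the logarithms. ∎
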